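# The Bertsimas–Grigni conjecture and universal tours in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 1989 conjecture of Bertsimas and Grigni that every linear order on the unit square, used as a travelling salesman heuristic, loses a factor $\Omega(\log n)$ on some set of $n$ points. We also improve both known bounds for the $N\times N$ grid, and show that the optimal ratio for randomized orders is $\Theta(\sqrt{\log n})$.

## 1. Introduction

Let $\prec$ be a linear order on $[0,1]^2$. For $S=\{s_1\prec\dots\prec s_n\}$ put $\operatorname{cost}(S)=\sum_i|s_{i+1}-s_i|$. Let $\operatorname{tsp}(S)$ be the length of a shortest path through $S$, and define
$$\rho_\prec(n)=\sup_{2\le |S|\le n}\frac{\operatorname{cost}(S)}{\operatorname{tsp}(S)}.$$
Divide the square into $N\times N$ equal *pixels*, with set of centres $G_N$. Let $g(N)$ be the minimum, over orders on $G_N$, of the worst ratio over all subsets of $G_N$.

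### Previous results

Platzman and Bartholdi [PB] gave an order with $\rho_\prec(n)=O(\log n)$. Bertsimas and Grigni [BG] showed that this is sharp for that order, and conjectured a logarithmic lower bound for every order. We use the formulation in [K, Conjecture 1.1].

Hajiaghayi, Kleinberg and Leighton [HKL] proved the lower bound $\Omega((\log n/\log\log n)^{1/6})$. Eades and Mestre [EaM] proved the conjecture for hierarchical orders. The best general lower bound, due to Kravaris [K], is $\Omega(\sqrt{\log n/\log\log n})$, with a constant depending on the order.

The stronger grid version of the conjecture was disproved by Christodoulou and Sgouritsa [CS]. As recorded in [K], the best bounds for the grid were those of [HKL] and [CS]:
$$c\left(\frac{\log N}{\log\log N}\right)^{1/6}\le g(N)\le \frac{C\log N}{\log\log N}.$$
For randomized orders I know of no earlier upper bound better than the deterministic ones.

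### New results

**Theorem 1.** For every linear order on $[0,1]^2$ there is $c_\prec>0$ such that $\rho_\prec(n)\ge c_\prec\log n$ for all $n\ge2$.

No measurability is assumed. By the gap theorem of Erschler and Mitrofanov [EM, Theorem IV], it follows that every order has either $\rho_\prec(n)=\Theta(\log n)$ or $\rho_\prec(n)=n-1$.

**Theorem 2.** There are absolute constants $c,C>0$ such that, for $N\ge3$,
$$c\sqrt{\log N}\le g(N)\le C(\log N)^{2/3}(\log\log N)^2 .$$
The same bounds hold for $\inf_\prec\rho_\prec(N)$. In particular, the constant in Theorem 1 must depend on the order.

**Theorem 3.** For each $n\ge 2$ there is a random order such that every fixed $S$ with $|S|\le n$ satisfies
$$\mathbb E\operatorname{cost}(S)\le C\sqrt{\log n}\,\operatorname{tsp}(S).$$
Conversely, for every random order some $S$ with $2\le|S|\le n$ satisfies $\mathbb E\operatorname{cost}(S)\ge c\sqrt{\log n}\,\operatorname{tsp}(S)$.

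The exact growth rate of $g(N)$ remains open.

### Method

Our starting point is the key estimate in Berger and Tessler's work on spin glasses [BT]. In a translation-invariant one-ended forest, the paths joining boundary points of an $N$-box occupy at least $cN\log N$ edges on average, although the boundary has length $O(N)$. The reason is that branches reaching distance $r$ have density at least $c/r$, so each dyadic scale contributes $cN$.

We transfer this count from forests to orders. Nested order intervals replace the branches, and a random line replaces the box boundary. Their lemma does not apply directly, because a tour can pass from one interval to the next at no extra cost. Lemma 5 supplies the missing single-scale estimate.

Backtracking along lines was used in [BG, HKL, K], and Lemma 4 adapts an argument of [EM]. The upper bounds use a new order built from slowly rotating strips, analysed with Jones's theorem [J].

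### A telescoping identity

For a partition $\mathcal P$ into order intervals, let $S[\mathcal P]$ consist of the first and last points of $S$ in each interval. If $\mathcal P'$ refines $\mathcal P$, then
$$\operatorname{cost}(S[\mathcal P'])-\operatorname{cost}(S[\mathcal P])=\sum_{A\in\mathcal P}\operatorname{ex}(A),\tag{1}$$
where
$$\operatorname{ex}(A)=\operatorname{cost}(S[\mathcal P']\cap A)-|\max(S\cap A)-\min(S\cap A)|\ge0.$$
We set $\operatorname{ex}(A)=0$ if $S\cap A=\emptyset$. We also use that adding points never decreases the cost.

## 2. Proof of Theorem 1

If $\rho_\prec(2s)\ge s$ for all $s\ge2$, there is nothing to prove. So fix $s\ge2$ with $\rho_\prec(2s)<s$.

**Lemma 4.** There is $B=B(s)$ such that every finite $G\subset[0,1]^2$ has nested partitions $\mathcal P_0,\mathcal P_1,\dots$ into order intervals, where $\mathcal P_k$ has at most $B4^k$ members, each of diameter at most $2^{-k}$.

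*Proof.* Let $r\le2$, and consider points $a_1\prec b_1\prec\dots\prec a_q\prec b_q$ with $r\le|a_i-b_i|<2r$. Cut the square by a grid whose cells have diameter $r/(10s)$. The pair of cells containing $(a_i,b_i)$ has at most $C_sr^{-2}$ possible values.

Suppose $s$ indices share a value, and let $D=|a_i-b_i|$ for one of them. The corresponding $2s$ points have cost at least $0.9(2s-1)D$ and lie on a path of length at most $1.2D$. Their ratio is at least $s$, a contradiction. Thus $q\le sC_sr^{-2}$. Summing over dyadic lengths gives $q\le C_s'r^{-2}$ assuming only $|a_i-b_i|\ge r$.

Now let $f_1=\min G$, and let $f_{i+1}$ be the first point after $f_i$ at distance more than $2^{-k-1}$ from it. Applying the bound to $(f_1,f_2),(f_3,f_4),\dots$ shows that there are $O_s(4^k)$ such points. Cutting just before each gives intervals of diameter at most $2^{-k}$. Define $\mathcal P_k$ using all the cuts from levels $0,\dots,k$. ∎

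### The single-scale estimate

Put $Z=[\frac7{16},\frac9{16}]^2$ and $\Omega=(0,1)^2\setminus[\frac14,\frac34]^2$. These sets are at distance $3/16$. Let $\mu$ be the usual measure $d\theta\,dp$ on lines. The lines meeting the unit square have measure $4$.

**Lemma 5.** For every $\alpha>0$ there are an integer $b\ge4$ and $\kappa>0$ with the following property. Let $J\subset Z$ have area at least $\alpha$. Let $E,F\subset\Omega$ be measurable, and suppose $E\cup F$ has density at least $\alpha$ in every dyadic square of side $2^{-b}$ contained in $\overline\Omega$. Then a set of lines of measure at least $\kappa$ contain a point of $J$ lying between two points of $E$ or between two points of $F$.

*Proof.* For bounded functions on the unit square, define
$$Xg(y,y')=\int_0^1g((1-t)y+ty')\,dt,\qquad T(f,g)=\iint f(y)f(y')Xg(y,y')\,dy\,dy'.$$
It suffices to prove $T(1_E,1_J)+T(1_F,1_J)\ge\kappa$. Indeed, $dy\,dy'=|\tau-\tau'|\,d\tau\,d\tau'\,d\mu$ in arclength coordinates along lines, and $\iint|\tau-\tau'|\,d\tau\,d\tau'<1$ on each chord of the square.

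First we check that $T$ is continuous under weak-* convergence of bounded sequences. Suppose $g_n\to0$ weak-*, and expand $\|Xg_n\|_2^2$ as an integral over $t,t',y,y'$. For $t\ne t'$, the map
$$(y,y')\mapsto\big((1-t)y+ty',\ (1-t')y+t'y'\big)$$
is linear and invertible. Since $g_n\otimes g_n\to0$ weak-*, the integral over $y,y'$ tends to zero. Dominated convergence gives $\|Xg_n\|_2\to0$. Also, $f_n\to f$ implies $f_n\otimes f_n\to f\otimes f$ weak-*. Continuity follows.

If no $b,\kappa$ work, take weak-* limits of counterexamples with $b\to\infty$ and $\kappa\to0$. We obtain $e,f\ge0$ on $\Omega$ and $g\ge0$ on $Z$ with
$$e+f\ge\alpha\ \text{ a.e. on }\Omega,\qquad \int g\ge\alpha,\qquad T(e,g)=T(f,g)=0.$$
Let $\chi=1$ where $e>0$, and $\chi=-1$ elsewhere in $\Omega$.

Change variables to $y=x-\tau u$ and $y'=x+\tau'u$, with $u$ a unit vector and $\tau,\tau'>0$. For almost every $x$ with $g(x)>0$,
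$$\chi(x-\tau u)=-\chi(x+\tau'u)\tag{2}$$
for almost all $(u,\tau,\tau')$ for which both points lie in $\Omega$. Hence $\chi(z)$ almost everywhere depends only on the direction of $z-x$. Therefore $(z-x)\cdot\nabla\chi=0$ as a distribution on $\Omega$.

Choose three such points $x$ that are not collinear. Subtracting their equations gives $\nabla\chi=0$. Since $\Omega$ is connected, $\chi$ is almost everywhere constant. This contradicts (2). ∎

### Summing over scales

Choose constants in the following order. Put
$$a=\frac1{64B},\qquad B'=4^6B,\qquad \alpha=\frac a{128B'}.$$
Take $b,\kappa$ from Lemma 5, and put $I=\lceil4^{b+2}/a^2\rceil$ and $H=Ib+10$.

Let $N=2^p$ and apply Lemma 4 to $G_N$. Identify each interval with the union of its pixels. For $k<p$, members of $\mathcal P_k$ then have diameter at most $2^{1-k}$.

For a line $\ell$, let $S_\ell$ be the set of centres of the pixels it meets. For almost every $\ell$ we have $|S_\ell|\le2N$ and $\operatorname{tsp}(S_\ell)\le2$.

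**Lemma 6.** If $k+H<p$, then
$$\int\big(\operatorname{cost}(S_\ell[\mathcal P_{k+H}])-\operatorname{cost}(S_\ell[\mathcal P_k])\big)\,d\mu(\ell)\ge\kappa4^{-H}.$$

*Proof.* For $A\in\mathcal P_k$, let $f^A_j$ be the conditional expectation of $1_A$ on dyadic squares of side $2^{-j}$. Martingale increments are orthogonal, and the areas of the sets $A$ sum to one. So some $j\in\{k,k+b,\dots,k+(I-1)b\}$ satisfies
$$\sum_A\|f^A_{j+b}-f^A_j\|_2^2\le1/I.\tag{3}$$

Put $h=2^{-j}$. Consider pairs $(A,Q)$, where $A\in\mathcal P_k$ and $Q$ is a dyadic square of side $h$. Give each pair mass $\operatorname{area}(A\cap Q)\le h^2$. The total mass is one. Discard three kinds of pairs.

1. *The density of $A$ in $Q$ is less than $a$.* The squares meeting a given $A$ have total area at most $16\cdot4^{-k}$. These pairs have mass at most $16Ba=1/4$.

2. *The density is at least $a$, but it is less than $a/2$ in some dyadic subsquare of side $2^{-b}h$.* Each such pair contributes at least $a^24^{-b-1}h^2$ to (3). These pairs have mass at most $4^{b+1}/(a^2I)\le1/4$.

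3. *The set $A\cap Q$ meets more than $B'$ members of $\mathcal P_{j+4}$.* Each member has diameter at most $h/8$, so it meets at most four squares $Q$. These pairs have mass at most $4^5B/B'=1/4$.

Mass at least $1/4$ survives. Each $A$ has area at most $4\cdot4^{-k}$, so at least $4^k/16$ intervals $A$ belong to a surviving pair.

Fix a surviving pair $(A,Q)$, and let $Z_Q,\Omega_Q$ be the scaled copies of $Z,\Omega$ in $Q$. The area of $A\cap Z_Q$ is at least $ah^2/128$. So some $J\in\mathcal P_{j+4}$ contained in $A$ has $\operatorname{area}(J\cap Z_Q)\ge\alpha h^2$. Since $\operatorname{diam}J\le h/8$, it misses $\Omega_Q$. Split $A\cap\Omega_Q$ into the part $E$ preceding $J$ and the part $F$ following $J$.

By Lemma 5, lines of total measure at least $\kappa h$ contain points $y,x,y'\in A$ such that:

- $x$ lies on the segment $[y,y']$, at distance at least $3h/16$ from both ends;
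- the pixel of $x$ precedes both other pixels or follows both.

List these points in the order of their pixels as $z_1,z_2,z_3$. Then
$$|z_1-z_2|+|z_2-z_3|-|z_1-z_3|\ge3h/8.$$
Replace each $z_i$ by the first point of $S_\ell$ in its $\mathcal P_{k+H}$-interval. This weakly preserves their order and moves each by at most $h/512$. The triangle inequality now gives $\operatorname{ex}(A)\ge h/4$.

By (1), the integral is at least $(4^k/16)(\kappa h)(h/4)\ge\kappa4^{-H}$. ∎

Sum Lemma 6 over $k=0,H,2H,\dots$. Some line has $|S_\ell|\le2^{p+1}$, $\operatorname{tsp}(S_\ell)\le2$, and
$$\operatorname{cost}(S_\ell)\ge\kappa4^{-H-1}\lfloor(p-1)/H\rfloor .$$
The constants $H$ and $\kappa$ depend only on $s$. Since $\rho_\prec$ is nondecreasing and at least one, Theorem 1 follows. ∎

## 3. The uniform lower bound

The next proposition implies the lower bounds in Theorem 2. Averaging over the order also gives the lower bound in Theorem 3.

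**Proposition 7.** For large $N$ there is a random set $S\subset G_N$, with $|S|\le N$ and $\operatorname{tsp}(S)\le1/4$, such that every order satisfies $\mathbb E\operatorname{cost}(S)\ge c\sqrt{\log N}-1$.

*Proof.* Let $M$ be the largest integer with $1000\cdot6^M\le N$. Let $q$ be the least odd integer with $q\ge100\sqrt M$, and put $\eta=\pi/(2q)$.

**The curve.** Start with a segment of length $1/10$. Replace it by a path of six equal segments with the same endpoints, making the successive angles
$$0,\ \eta,\ -\eta,\ -\eta,\ \eta,\ 0$$
with it. This list is a palindrome, so the operation does not depend on the orientation of the segment. Iterate $M$ times.

Level $k$ has $6^k$ edges of length $d_k=\frac1{10}(2+4\cos\eta)^{-k}$. All turning angles are at most $2\eta$. The final length is at most $e^{M\eta^2}/10\le1/5$.

Rotate the curve uniformly, and independently place its starting point uniformly in $[\frac15,\frac45]^2$. Let $S$ consist of the midpoints of the final edges, rounded to $G_N$. Rounding moves points by at most $1/N\le d_M/100$, so $\operatorname{tsp}(S)\le1/4$. The points descending from one level-$k$ edge form a *$k$-block*.

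**Separation.** Before rounding, points in distinct nonadjacent $k$-blocks are at distance at least $d_k/2$. To see this, take the first level $j\le k$ at which their edges are distinct and nonadjacent. These edges lie among twelve consecutive edges whose directions are within $3\eta$ of a fixed direction. Each block lies within $\eta d_j$ of its edge. Projecting onto the fixed direction gives distance at least $d_j(\cos3\eta-2\eta)\ge d_j/2$.

Adjacent midpoints are also at distance at least $d_M/2$. So rounding is injective, and it leaves nonadjacent $k$-blocks at distance at least $d_k/3$.

**An odd cycle.** Fix an order and $k\le M-2$. For $v\in[\frac25,\frac35]^2$ and an angle $\phi$, take the segment of length $d_{k+1}$ leaving $v$ in direction $\phi$. Subdivide it to level $M$ and round as above. This gives six $(k+2)$-blocks. Colour $(v,\phi)$ according to whether the minimum of the first block precedes the minimum of the last.

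Rotation by $\gamma=\pi+\pi/q$ returns to the identity after $q$ steps. Since $q$ is odd, some two consecutive directions in each such cycle have the same colour. Thus, for uniform $\phi$, the pairs $(v,\phi)$ and $(v,\phi+\gamma)$ have the same colour with probability at least $1/q$.

The second and third children of a level-$k$ edge leave their common vertex $v$ in directions differing by $\gamma$. With probability $1/9$, this vertex lies in $[\frac25,\frac35]^2$. Conditional on that event, its position and direction are independent and uniform.

If the two colours agree, the twelve block minima along these two children are not monotone. Hence the sequence of all $(k+2)$-block minima has at least $6^k/(9q)$ interior local extrema in expectation.

**Counting.** Local minima and maxima alternate. If a block minimum is a local minimum, its predecessor in $S$, when it exists, lies in a nonadjacent block. Let $n_k$ count the steps of the ordered path of length at least $d_k/3$. We obtain
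$$\mathbb En_{k+2}\ge\frac{6^k}{18q}-2.$$
Summing a geometric series for each step gives $\sum_kd_kn_k\le4\operatorname{cost}(S)$. Since $d_{k+2}6^k\ge1/360$,
$$4\,\mathbb E\operatorname{cost}(S)\ge\frac{M-1}{6480q}-1.\qquad∎$$

## 4. The upper bounds

Constants in this section are absolute.

### 4.1 The rotating order

Let $m\ge4$ be a power of two, and put $\delta=\pi/m$. Given an angle $\phi$ and shifts $\xi_k\in[0,1)$, define for $k\ge0$
$$u_k=(\cos(\phi+k\delta),\sin(\phi+k\delta)),\qquad a_k(x)=\lfloor2^k\langle x,u_k\rangle+\xi_k\rfloor .$$
Order points lexicographically by $(a_0,a_1,\dots)$.

**Proposition 8.** Let $2\le|S_0|\le n$, $L=\operatorname{tsp}(S_0)$ and $M=\lceil\log_2n\rceil$.

(a) If $\phi$ and the $\xi_k$ are independent and uniform, then $\mathbb E\operatorname{cost}(S_0)\le C(m+M/m)L$.

(b) If $\phi=0$ and all $\xi_k=0$, then $\operatorname{cost}(S_0)\le C(\log m)^2(m^2+M/m)L$.

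Taking $m\asymp\sqrt M$ in (a) completes Theorem 3. Taking $m\asymp M^{1/3}$ in (b), with $n=N^2$, completes Theorem 2.

The lines where $a_k$ jumps are *lines of level $k$*. A *$k$-cell* is a set on which $a_0,\dots,a_{k-1}$ have prescribed values. The $k$-cells are convex order intervals. We now write $\mathcal P_k$ for this partition.

Put $r_k=4m2^{-k}$. For $k\ge2$:

- **(F1)** Every $k$-cell has diameter less than $r_k$.
- **(F2)** Every $k$-cell contains at most nine $(k+1)$-cells.
- **(F3)** If $x\prec y$ lie in one $k$-cell and $|x-y|>r_{j+1}$, then $\langle y-x,u_a\rangle>0$ for some $a\in[k,j]$.

Indeed, a difference $v$ of two points in a $k$-cell satisfies $|\langle v,u_{k-1}\rangle|<2^{1-k}$ and $|\langle v,u_{k-2}\rangle|<2^{2-k}$. So $|v|\le6\cdot2^{-k}/\sin\delta\le3m2^{-k}$. This proves (F1) and shows that we have defined a linear order. The identity $u_k=2\cos\delta\,u_{k-1}-u_{k-2}$ gives (F2). For (F3), take the first index at which the labels differ.

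### 4.2 A common estimate

Let $\Gamma$ be a shortest path through $S_0$, and let $D$ be its diameter. Let $k_0$ be the least index with $r_{k_0}\le D/5$. Then $k_0>2$ and $r_{k_0}>D/10$. Put $k_1=k_0+M$.

Enlarge $S_0$ to a set $S\subset\Gamma$ whose consecutive points along $\Gamma$ are at most $r_{k_1}$ apart, with $|S|r_{k_1}\le2L$. It suffices to bound $\operatorname{cost}(S)$.

For $k\ge k_0$, let $\mathcal D_k$ be the half-open dyadic squares of side $r_k$ that meet $\Gamma$. Write $R_k(x)$ for the one containing $x$, and $r(R)$ for the side of $R$. Let the narrowest strip containing $\Gamma\cap5R$ have width $\beta(R)r(R)$ and unit direction $e(R)$. Here $5R$ is the concentric dilate. Put
$$\theta_k(R)=|\langle e(R),u_k\rangle|.$$

We have
$$\sum_{R\in\mathcal D_k}r(R)\le CL,\qquad\sum_{k\ge k_0}\sum_{R\in\mathcal D_k}\beta(R)^2r(R)\le CL.\tag{4}$$
The first bound follows by cutting $\Gamma$ into arcs of length at most $r_k$. The second is Jones's theorem [J] for a planar curve of length $L$. It is usually stated with $3R$. Our version follows because $5R$ lies in the triple of the parent of $R$.

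If $x,y\in\Gamma\cap5R$ and $|x-y|\ge r(R)/2$, the line $xy$ makes angle at most $\pi\beta(R)$ with $e(R)$. Consequently, if $R\in\mathcal D_k$ and $x\in\Gamma$ is within $r_k/2$ of $R$, then
$$\angle\big(e(R),e(R_{k+1}(x))\big)\le\pi\big(\beta(R)+\beta(R_{k+1}(x))\big).\tag{5}$$
To see this, choose $y\in\Gamma$ with $|x-y|=r_k/2$. These angles are between unoriented lines.

Let $k_0\le k<k_1$. Call a $k$-cell $Q$ *branching* if $S\cap Q$ meets at least two $(k+1)$-cells. Only branching cells contribute to (1), and there are fewer than $|S|$ of them over all levels.

A *$k$-step* is a pair $(x,y)$ of consecutive points of $S[\mathcal P_{k+1}]\cap Q$, for a branching $k$-cell $Q$. Each such cell has at most 17 steps.

For each branching $Q$, choose a point of $S\cap Q$ and a point of $\Gamma$ at distance $r_k$ from it. Let $e_Q$ be a unit vector parallel to their difference, with $\langle e_Q,u_k\rangle\ge0$. Writing $w=y-x$, we have
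$$\operatorname{ex}(Q)\le\sum_{\text{steps of }Q}\big(|w|-\langle w,e_Q\rangle\big).$$
Steps with $|w|\le r_{k_1}$ contribute at most $34|S|r_{k_1}\le CL$ in total.

Every other $k$-step has $r_{j+1}<|w|\le r_j$ for some $k\le j<k_1$. Among $R_k(x),\dots,R_j(x)$, let $R$ be the first with largest $\beta$. Say that the step has *type* $(R,k,j)$, and put
$$\sigma=(j-k+1)(\delta+\beta(R)).$$
Both endpoints of the step lie in $5R$. The two points defining $e_Q$ lie in $5R_k(x)$. By the angle bounds, the lines spanned by
$$e_Q,\ e(R_k(x)),\ \dots,\ e(R_j(x)),\ w$$
make pairwise angles at most $C\sigma$.

If $\langle w,e_Q\rangle\ge0$, the step therefore contributes at most $C\min(\sigma^2,1)|w|$. Otherwise $\big|w/|w|+e_Q\big|\le C\sigma$, and (F3) gives $a\in[k,j]$ with
$$0<\langle w/|w|,u_a\rangle\le-\langle e_Q,u_k\rangle+C\sigma.$$
In this case $\theta_k(R)\le C_1\sigma$, and the contribution is at most $2|w|$.

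Let $W(R,k,j)$ count the steps of type $(R,k,j)$. Since $\operatorname{cost}(S)\le\operatorname{cost}(S[\mathcal P_{k_1}])+|S|r_{k_1}$, we conclude that
$$\begin{aligned}\operatorname{cost}(S)\le{}&\operatorname{cost}(S[\mathcal P_{k_0}])+CL\\&+C\sum_{(R,k,j)}r_jW(R,k,j)\Big(\min(\sigma^2,1)+\mathbf 1_{\{\theta_k(R)\le C_1\sigma\}}\Big).\end{aligned}\tag{6}$$

### 4.3 Proof of Proposition 8(a)

Put $K(R)=\operatorname{conv}(\Gamma\cap5R)$. Let $Y(R,b)$ be the number of lines of level at most $b$ meeting $K(R)$, plus the number of pairs of these lines crossing in $K(R)$. Almost surely no point of $S$ lies on a line. So $S\cap5R$ meets at most $1+Y(R,b)$ of the $(b+1)$-cells.

Fix a type $(R,k,j)$ that can occur, with $R\in\mathcal D_i$. Each ancestor $R'$ of $R$ at a level $i'\in[k,i]$ has $\beta(R')\le\beta(R)$. We claim that, for $k\le b\le i'$,
$$\mathbb E[Y(R',b)\mid\phi]\le Cm2^{b-i'}(\theta_k(R)+\sigma).\tag{7}$$

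For $a\le b$, the width of $K(R')$ in direction $u_a$ is at most $Cr_{i'}(\theta_k(R)+\sigma+(b-a)\delta)$. The expected number of level-$a$ lines meeting it is $2^a$ times this width. Also, $K(R')$ has area at most $8\beta(R)r_{i'}^2$, and crossings of levels $a<a'$ have intensity at most $2^{a+a'}(a'-a)\delta$. Summing over levels proves (7).

Now take $b=\lfloor(k+i)/2\rfloor$, and let $R'$ be the level-$b$ ancestor of $R$. We claim that
$$W(R,k,j)\le34\big(Y(R,b)+Y(R',k)\big).\tag{8}$$
Since $W\le17(1+Y(R,b))$, it suffices to show that $W>0$ and $Y(R,b)=0$ imply $Y(R',k)\ge1$.

In that case, the endpoints $x,y$ of a step lie in one $(b+1)$-cell. They are therefore the first and last points of $S$ in a single $(k+1)$-cell $Q'$. Since cells are order intervals, all of $S\cap Q'$ lies in that $(b+1)$-cell.

Walking along $\Gamma$, we find $z\in S$ with $r_{b+1}\le|z-x|\le r_b$. By (F1), $z\notin Q'$. So a line of level at most $k$ meets $[x,z]\subset K(R')$. This proves (8).

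Combining (7) and (8),
$$\mathbb E[W(R,k,j)\mid\phi]\le Cm2^{-(i-k)/2}(\theta_k(R)+\sigma).$$
Since $\phi$ is uniform, $\mathbb P(\theta_k(R)\le C_1\sigma)\le C\sigma$. The expected contribution of this type to (6) is thus at most
$$Cm\,r(R)\,2^{-(j-i)}2^{-(i-k)/2}(j-k+1)^2(\delta+\beta(R))^2.$$
Summing over $k\le i\le j$ gives $Cm\,r(R)(\delta^2+\beta(R)^2)$. By (4), the sum over $R$ is at most $C(M/m+m)L$.

Finally, $\mathcal D_{k_0}$ has boundedly many squares, and the computation for (7) gives $\mathbb EY(R,k_0)\le Cm$ for each. Hence $\mathbb E\operatorname{cost}(S[\mathcal P_{k_0}])\le CmD\le CmL$. ∎

### 4.4 Proof of Proposition 8(b)

Put $t=3\log_2m$. Every line of level $a$ is now also a line of level $a+m$. Hence the $k$-cells are unions of faces, edges and vertices of the arrangement of lines of levels $\max(0,k-m),\dots,k-1$.

A set of diameter at most $10r_k$ meets $O(m)$ of these lines, as does its convex hull. It therefore meets $O(m^2)$ of the $k$-cells. In particular,
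$$\operatorname{cost}(S[\mathcal P_{k_0}])\le Cm^2L.$$
It also follows that there are at most $Cm^2L/r_k$ steps at level $k$. Types with $j-k\ge t$ have $r_j\le r_k/m^3$, so they contribute at most $CML/m$ to (6).

For the remaining types we need two lemmas.

**Lemma 9.** If $R\in\mathcal D_i$ and $k\le i$, the $k$-steps with both endpoints in $5R$ have total length at most $Ct(1+m\beta(R))r(R)$.

*Proof.* Write $r=r(R)$ and $\beta=\beta(R)$. Enclose $\Gamma\cap5R$ in a rectangle $T$ with sides $8r$ and $(\beta+\delta)r$. The total length is at most $17\sum_Q\operatorname{diam}(Q\cap T)$, summed over $k$-cells.

Bound each diameter by the sum of its projections onto two perpendicular sides of $T$. A generic line parallel to a side meets at most $1+2\nu$ cells in $T$ if it crosses $\nu$ arrangement lines there. Integrating shows that the sum of diameters is at most the perimeter of $T$ plus four times the length of the arrangement inside $T$.

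Level $a$ contributes length at most $2^a\operatorname{area}(T)$ plus the longest chord of $T$ in its direction. The area terms sum to at most $Cm(\beta+\delta)r$.

A chord at angle $\psi$ to $e(R)$ has length at most $\min(Cr,(\beta+\delta)r/|\sin\psi|)$. The directions are spaced by $\delta$ modulo $\pi$. So the chord terms sum to at most $Cr+C(\beta+\delta)rm\log m$. ∎

Call $R$ *flat* if $\beta(R)\le1/(4m)$, and *rough* otherwise. By (4),
$$\sum_{R\text{ rough}}(1+m\beta(R))r(R)\le Cm^2L.\tag{9}$$

Suppose a step $(x,y)$ has type $(R,k,j)$, with $R$ flat and $j-k<t$. Then $R_k(x)$ is flat and $\sigma\le2t\delta$. If the indicator in (6) equals one, then $\theta_k(R_k(x))\le C_2t\delta$ for an absolute constant $C_2$. Call a flat square $R\in\mathcal D_k$ *aligned* if $\theta_k(R)\le C_2t\delta$.

**Lemma 10.** The aligned squares at levels $k_0\le k<k_1$ have total side length at most $Ct(m^2+M/m)L$.

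*Proof.* Consider a nested chain of flat squares at consecutive levels. By (5), the angle from $e(R)$ to $u_k$, taken modulo $\pi$, advances by between $\delta/2$ and $3\delta/2$ at each level. Thus a chain of at most $m$ squares has at most $Ct$ members satisfying
$$\theta_k(R)\le(C_2t+2)\delta,\qquad R\in\mathcal D_k.\tag{10}$$

For each aligned $R\in\mathcal D_k$, choose a connected set $X_R\subset\Gamma$ of diameter at least $r_k/2$, lying within $r_k/2$ of $R$. Fix $d\in\{1,\dots,m\}$. For $x\in X_R$, stop at the first rough square among $R_{k+1}(x),\dots,R_{k+d}(x)$, or at the last square if all are flat. The stopping squares cover $X_R$, so their sides sum to at least $r_k/3$.

A given $R'\in\mathcal D_j$ is a stopping square for at most $Ct$ aligned squares $R$. Indeed, unless $k=j-1$, its ancestors at levels $k+1,\dots,j-1$ are flat. By (5), the ancestor at level $k+1$ satisfies (10). This leaves $Ct$ choices of $k$, with at most nine choices of $R$ for each.

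Moreover, if $R'$ is flat, then $d=j-k$ is forced. Summing over $R$ and averaging over $d$ gives
$$\sum_{R\text{ aligned}}r(R)\le Ct\Bigg(\sum_{R'\text{ rough}}r(R')+\frac1m\sum_{j=k_0}^{k_1+m}\sum_{R'\in\mathcal D_j}r(R')\Bigg).$$
Now apply (4) and (9). ∎

We can now bound the terms of (6) with $j-k<t$, using $r_j<2|w|$.

- **Rough $R$.** Each such square occurs with at most $t$ values of $k$. Lemma 9 and (9) bound the total by $Ct^2m^2L$.
- **Flat $R$, the $\sigma^2$ term.** Apply Lemma 9 to the flat squares $R_k(x)$. By (4), the total is at most $Ct(t\delta)^2ML\le Ct^2ML/m$.
- **Flat $R$, the indicator term.** Here $R_k(x)$ is aligned. Lemmas 9 and 10 bound the total by $Ct^2(m^2+M/m)L$.

This proves Proposition 8(b), and completes the proofs of Theorems 2 and 3. ∎

## References

[BG] D. Bertsimas and M. Grigni, *Worst-case examples for the spacefilling curve heuristic for the Euclidean traveling salesman problem*, Oper. Res. Lett. 8 (1989), 241–244.

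[BT] N. Berger and R. J. Tessler, *No percolation in low temperature spin glass*, arXiv preprint, October 2016.

[CS] G. Christodoulou and A. Sgouritsa, *An improved upper bound for the universal TSP on the grid*, SODA 2017.

[EaM] P. Eades and J. Mestre, *An optimal lower bound for hierarchical universal solutions for TSP on the plane*, COCOON 2020.

[EM] A. Erschler and I. Mitrofanov, *Assouad–Nagata dimension and gap for ordered metric spaces*, arXiv:2109.12181.

[HKL] M. T. Hajiaghayi, R. Kleinberg and T. Leighton, *Improved lower and upper bounds for universal TSP in planar metrics*, SODA 2006.

[J] P. W. Jones, *Rectifiable sets and the traveling salesman problem*, Invent. Math. 102 (1990), 1–15.

[K] C. Kravaris, *Lower bounds for the universal TSP on the plane*, arXiv:2412.16448.

[PB] L. K. Platzman and J. J. Bartholdi III, *Spacefilling curves and the planar travelling salesman problem*, J. ACM 36 (1989), 719–737.
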